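\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,dsfont,hyperref}

\newtheoremstyle{break}{}{}{\itshape}{}{\bfseries}{.}{\newline}{}
\theoremstyle{break}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}

\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\1}{\mathds{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\fin}{f_{\rm int}}
\newcommand{\off}{{\rm off}}

\title{Derivation of the shape-dependent free energy of dipolar fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

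\begin{document}
\maketitle

\begin{abstract}
We study classical or quantum particles which carry permanent dipole moments and fill a large container placed in an applied field. For every superstable interaction, every temperature and every density below close packing, we prove that the free energy per unit volume converges. The limit is the minimum of a macroscopic functional, made of a convex local term which does not depend on the container and of the energy of the demagnetizing field. This proves, for permanent moments, a conjecture of Banerjee, Griffiths and Widom, and answers a question of Lebowitz on hard-core dipoles in the continuum. The field of the particles converges to the solution of the macroscopic Maxwell equations. We also obtain the limit of the free energy for quantum spins on a lattice and for general matrix-valued kernels of degree $-3$.
\end{abstract}

\tableofcontents

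\section{Introduction}

It has been known since Poisson that the field inside a magnetized or polarized body depends on its shape, however large the body is. The reason is that two dipoles interact like $|x|^{-3}$, which just fails to be integrable. For the same reason, polar liquids, ferrofluids and dipolar quantum gases fall outside the standard theory of the thermodynamic limit \cite{Ruelle}.

In 1968, Griffiths \cite{Gri} proved that classical and quantum dipoles on a lattice have a shape-independent free energy when no field is applied. Thirty years later, Banerjee, Griffiths and Widom \cite{BGW} extended this to fluids. Both proofs cancel the interaction between two parts of the sample by reversing all the moments in one of them, and an applied field destroys this symmetry. It was conjectured in \cite{BGW} that the limit still exists in a field, and that the shape only enters through the internal field and an explicit demagnetizing energy. As recalled in \cite{Lat}, Lebowitz posed this problem both for lattice dipoles and for hard-core dipoles in the continuum. The recent preprint \cite{Lat} treats classical dipoles on a lattice. Other works rely on charge symmetry \cite{FP}, on a small activity \cite{Dim} or on diagrammatic expansions \cite{AB}. To our knowledge, the conjecture has remained open for fluids and for quantum systems.

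We prove it here in both cases. The limit is described by a profile $s=(\rho,m)$, where $\rho$ is the density and $m$ the magnetization, and by the functional
\begin{equation}\label{functional}
\cE(s)=\int_{\R^3} f(\rho,m)+\frac12\int_{\R^3} m\cdot (K\star m)+\int_{\R^3}\big(V\rho-h\cdot m\big).
\end{equation}
The function $f$ is a local free energy, which depends only on the particles and on the temperature. In the last term, $V$ is an external potential and $h$ is the applied field. The second term contains the dipolar tensor
\begin{equation*}
K_{dip}(x)=\frac{1}{|x|^3}\Big(\mathrm{Id}-3\,\frac{x\otimes x}{|x|^2}\Big)
\end{equation*}
or, more generally, any kernel
\begin{equation}\label{kernel}
K(x)=\frac{\Omega(x/|x|)}{|x|^3},\qquad \int_{\mathbb S^2}\Omega=0,
\end{equation}
with $\Omega$ even, Lipschitz and valued in the real symmetric $q\times q$ matrices. The convolution is a principal value. Kernels of this form also describe elastic interactions in alloys \cite{FPL}. Given a container $\Lambda$ of unit volume and a mean density $\varrho$, we set
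\begin{equation}\label{def_e}
\boxed{e(\varrho):=\inf\Big\{\cE(s)\,:\,s\in L^2(\Lambda,\R^{1+q}),\ \int_\Lambda\rho=\varrho\Big\}.}
\end{equation}

On the microscopic side, $N$ particles with moments $\mu_i$ move in the dilated container $L\Lambda$, with the Hamiltonian
\begin{equation}\label{H}
H_{N,L}=\sum_{i=1}^N\Big(-\Delta_{x_i}+V(x_i/L)-h(x_i/L)\cdot\mu_i\Big)+\sum_{1\le i<j\le N}w_{ij}.
\end{equation}
The Laplacians are omitted for classical particles, and the pair potential $w_{ij}$ behaves like $\mu_i\cdot K(x_i-x_j)\mu_j$ at large distances. If $F_L(N)$ denotes the free energy of \eqref{H}, our main result reads
\begin{equation*}
\boxed{\lim_{\substack{L\to\infty\\ N/L^3\to\varrho}}\frac{F_L(N)}{L^3}=e(\varrho).}
\end{equation*}
There is no small parameter, and phase transitions are allowed.

Our starting point is Triay's derivation of the dipolar Gross--Pitaevskii energy \cite{Tri}. There the kernel \eqref{kernel} is controlled through the boundedness of its Fourier transform, which dominates the interaction by a second moment of the state. Stability bounds this moment, and the state can then be replaced by a mixture of product states. We carry this scheme over to a fixed density. The moment is now the sum of the squares of the local particle numbers, and the products are taken over large cells instead of particles. Since $K$ is scale invariant, the cells interact as strongly as the particles do, whatever their size. But $K$ is bounded on $L^2$, and the magnetization cannot oscillate in $L^2$ at all scales at once. At a well chosen scale, the cells therefore interact as if each were uniformly magnetized.

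The remaining tools are classical. Coarse graining goes back to the theory of Kac potentials \cite{LP,GP}, and the averaging over grids and the localization in Fock space to the theory of Coulomb systems \cite{CLY,HLS}. The choice of the scale is the energy increment argument of regularity lemmas \cite{Tao}. The unsharp measurement of macroscopic observables is an idea of von Neumann \cite{vN}. Continuum limits of prescribed dipole arrays were studied in \cite{JM}, and the laminates which make the dipolar problem convex come from micromagnetics \cite{JK,DeS}.

Section \ref{sec_results} contains the definition of $f$, the properties of the functional and the convergence theorems. The latter are proved in Section \ref{sec_proof}. Two appendices deal with the convexity in the dipolar case and with lattice spins.

\section{Main results}\label{sec_results}

We fix a temperature $T\ge0$ and consider two kinds of particles.

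A \emph{classical} particle has a position and an orientation $\omega$ in some probability space. Its moment $\mu(\omega)\in\R^q$ is a bounded measurable function. A state in a bounded open set $G$ is a symmetric probability density $\gamma$ with respect to $\sum_n \frac1{n!}d^nx\,d^n\omega$. We put $\Ent(\gamma)=-\int\gamma\log\gamma$ and $\cF^0(\gamma)=-T\Ent(\gamma)$, which is zero if $T=0$.

A \emph{quantum} particle has the state space $L^2(G,\mathbb C^d)$, and the components $\mu^1,\dots,\mu^q$ of its moment are Hermitian $d\times d$ matrices. They need not commute. A state is a density matrix $\gamma$ on the bosonic or fermionic Fock space which commutes with the particle number $\cN$. We put $\Ent(\gamma)=-\tr\gamma\log\gamma$ and $\cF^0(\gamma)=\av{\sum_i-\Delta_{x_i}}_\gamma-T\Ent(\gamma)$, with Dirichlet conditions. This is $+\infty$ if the kinetic energy is infinite.

All the states below have a bounded number of particles. The pair potential is translation invariant and symmetric in the two particles, and it has the form $w=v+u$. The core $v$ takes values in $[0,+\infty]$ and vanishes for $|x|\ge1$. It may depend on the orientations in the classical case, and it is a scalar in the quantum case. The tail $u$ may depend on the orientations or the spins, and satisfies
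\begin{equation}\label{tail}
\big\|u_{12}(x)-\1_{|x|\ge1}\,\mu_1\cdot K(x)\mu_2\big\|\le C(1+|x|)^{-3-\alpha}
\end{equation}
for some $\alpha\in(0,1/2]$. Here $\|\cdot\|$ is the supremum over the orientations, or the operator norm on the spins, at fixed positions. Let $n_z$ be the number of particles in the unit cube $z+[0,1)^3$. We assume that $w$ is superstable \cite{Rue70}: there are $A,B>0$ such that, for all configurations,
\begin{equation}\label{superstab}
U:=\sum_{i<j}w_{ij}\ \ge\ AQ-B\cN,\qquad Q:=\sum_{z\in\Z^3}n_z^2 .
\end{equation}
Note that $\cN\le Q$. We write $\cF(\gamma)=\cF^0(\gamma)+\av U_\gamma$ and, for $g:\R^3\to\R^{1+q}$ bounded and continuous,
\[
S_L(g)=L^{-3}\sum_i g(x_i/L)\cdot(1,\mu_i).
\]
The container $\Lambda$ is bounded and open, with $|\Lambda|=1$ and $|\partial\Lambda|=0$. The functions $V$ and $h$ are bounded and continuous on $\R^3$. The free energy is
\begin{equation}\label{def_F}
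F_L(N)=\inf\big\{\cF(\gamma)+L^3\av{S_L(V,-h)}_\gamma\,:\,\gamma\text{ is an $N$-particle state in }L\Lambda\big\}.
\end{equation}
It equals $-T$ times the logarithm of the canonical partition function if $T>0$, and the ground state energy if $T=0$.

\subsection{Properties of the macroscopic functional}

By \cite[Corollary 4.5]{Duo}, the principal value of a kernel \eqref{kernel} has a bounded Fourier transform, homogeneous of degree zero. The form $D(m,m')=\frac12\int m\cdot(K\star m')$ and $D(m)=D(m,m)$ therefore satisfy
\begin{equation}\label{CZ}
|D(m,m')|\le C\|m\|_{L^2}\|m'\|_{L^2},\qquad D\big(m(\cdot/L)\big)=L^3D(m).
\end{equation}

We define $f$ by means of periodic states. A \emph{pattern} $\pi=(\ell,\gamma)$ consists of an integer $\ell\ge3$ and of a state $\gamma$ in $(1,\ell-1)^3$, with a fixed number $n\ge0$ of particles and with $\cF(\gamma)<\infty$. Its mean profile is
\[
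s_\pi=(\rho_\pi,m_\pi)=\ell^{-3}\Big(n,\big\langle\textstyle\sum_i\mu_i\big\rangle_\gamma\Big).
\]
Place independent copies of $\gamma$ in the cells $\cC_j=\ell(j+[0,1)^3)$, $j\in\Z^3$. Let $W_j$ be the expected interaction between the copies in $\cC_0$ and $\cC_j$, to which the core does not contribute. We set
\begin{equation}\label{def_phi}
\varphi(\pi)=\frac1{\ell^3}\bigg(\cF(\gamma)-D(m_\pi\1_{\cC_0})+\frac12\sum_{j\ne0}\Big(W_j-2D(m_\pi\1_{\cC_0},m_\pi\1_{\cC_j})\Big)\bigg).
\end{equation}
Both terms in the last parenthesis equal $\ell^6m_\pi\cdot K(\ell j)m_\pi+O(|j|^{-3-\alpha})$, so the series converges absolutely. The local free energy is the lower semicontinuous function
\begin{equation}\label{def_f}
f(s)=\sup_{\varepsilon>0}\ \inf\big\{\varphi(\pi)\,:\,|s_\pi-s|<\varepsilon\big\}.
\end{equation}
It does not depend on $\Lambda$, $V$ or $h$. It satisfies $f(s_\pi)\le\varphi(\pi)$, and it is infinite outside a cone $\{|m|\le C\rho\}$. We let $\rho_{\max}=\sup\{\rho:f(\rho,m)<\infty\text{ for some }m\}$. This is the close packing density for hard spheres, and it is infinite if $v$ is locally bounded away from the origin. Finally, $\cE_0$ denotes the functional \eqref{functional} with $V=0$ and $h=0$.

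\begin{theo}[Stability of the functional]\label{theo_stab}
We have $f(0)=0$ and $f(s)\ge-C(1+|s|^2)$. Every $s\in L^2$ of bounded support satisfies
\begin{equation}\label{macro_stab}
\cE_0(s)\ge\frac A2\int\rho^2-C|\{s\ne0\}|,\qquad \cE(s)\ge C^{-1}\|s\|_{L^2}^2-C|\{s\neq0\}|.
\end{equation}
\end{theo}

The proof uses the following trial states, which will also give the upper bound on $F_L(N)$.

\begin{lem}[Piecewise periodic states]\label{lem_trial}
Let $G_1,\dots,G_J$ be disjoint closed cubes, let $\pi_a=(\ell_a,\gamma_a)$ be patterns, and let $s=\sum_as_{\pi_a}\1_{G_a}$. Let $\gamma_L$ be the product of copies of $\gamma_a$, one in each cell $\ell_a(j+[0,1)^3)$ contained in $LG_a$, for $a=1,\dots,J$. Then, as $L\to\infty$,
\[
\frac{\cF(\gamma_L)}{L^3}\to\sum_a|G_a|\varphi(\pi_a)+D(m),\qquad \av{S_L(g)}_{\gamma_L}\to\int g\cdot s,\qquad\liminf\frac{\av Q_{\gamma_L}}{L^3}\ge\int\rho^2 .
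\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem_trial}]
Let $m_L$ be equal to $m_{\pi_a}$ on the cells chosen in $LG_a$ and to zero elsewhere. As $\cF^0$ is additive on products,
\[
\cF(\gamma_L)-D(m_L)=\sum_{\cC}\big(\cF(\gamma_\cC)-D(m_L\1_\cC)\big)+\frac12\sum_{\cC\ne\cC'}\big(W_{\cC\cC'}-2D(m_L\1_\cC,m_L\1_{\cC'})\big),
\]
where $\gamma_\cC$ is the state in $\cC$ and $W_{\cC\cC'}$ is the expected interaction of two cells. The terms of the last sum are $O((1+\dist(\cC,\cC'))^{-3-\alpha})$. Hence the right side is $L^3\sum_a|G_a|\varphi(\pi_a)+o(L^3)$. Since $m_L(L\,\cdot)\to m$ in $L^2$, the first limit follows from \eqref{CZ}. The second one is a limit of Riemann sums. For the third one, a cell of side $\ell$ with $n$ particles contributes at least $n^2/\ell^3$ to $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_stab}]
The pressure of the ideal gas at a chemical potential $-t\le-1$ is at most $C/t$. In the quantum case this follows from the bound $\tr e^{\beta\Delta}\le d\,|G|(4\pi\beta)^{-3/2}$ for the Dirichlet Laplacian. Thus every state in $G$ satisfies
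\begin{equation}\label{ideal}
\cF^0(\gamma)\ge-t\av\cN_\gamma-C|G|/t,\qquad t\ge1 .
\end{equation}
Applying \eqref{superstab} and \eqref{ideal} to the states of Lemma \ref{lem_trial}, we get
\begin{equation}\label{tiled_stab}
\sum_a|G_a|\varphi(\pi_a)+D(m)\ge\int\big(A\rho^2-(B+t)\rho\big)-\frac Ct\sum_a|G_a| .
\end{equation}
For a single cube this gives $f(s)\ge-C|m|^2-(B+t)\rho-C/t$. This is the lower bound on $f$, and it shows that $f(0)\ge0$. The empty pattern gives $f(0)\le0$.

Now let $O$ be bounded and open, and let $s\in L^2(O)$ with $\int f(s)<\infty$. We claim that there are profiles $s^{(n)}$ as in Lemma \ref{lem_trial}, with all the cubes inside $O$, such that
\begin{equation}\label{approx}
s^{(n)}\to s\ \text{ in }L^2,\qquad\limsup_{n\to\infty}\sum_a|G_a^{(n)}|\,\varphi(\pi_a^{(n)})\le\int f(s).
\end{equation}
Indeed, first replace $s$ by $0$ where $|s|+|f(s)|$ is large. Then cut the range of $(s,f(s))$ into finitely many small pieces and choose one value of $s$ in each. This reduces the claim to a function with finitely many values. Its level sets can be approximated in measure by disjoint finite unions of closed cubes in $O$, and each of its values can be approximated by a pattern, by \eqref{def_f}.

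We insert \eqref{approx} in \eqref{tiled_stab}, with $t=1$, and let $|O|$ decrease to $|\{s\ne0\}|$. This gives the first inequality in \eqref{macro_stab}. The second one follows since $|m|\le C\rho$ and $V,h$ are bounded.
\end{proof}

For $K=K_{dip}$ we have $\widehat K(p)=4\pi(\Gamma(p)-\mathrm{Id}/3)$, with $\Gamma(p)=p\otimes p/|p|^2$. The field created by a magnetization $m$ is $H_m=-4\pi\Gamma(-i\nabla)m$. It is the $L^2$ solution of
\[
\operatorname{curl}H_m=0,\qquad\operatorname{div}(H_m+4\pi m)=0\qquad\text{in }\R^3 .
\]
We call \emph{intrinsic free energy} the lower semicontinuous convex envelope $\fin$ of $f(\rho,m)-\frac{2\pi}3|m|^2$, and we set
\[
\cE_{dip}(s)=\int_\Lambda\big(\fin(\rho,m)+V\rho-h\cdot m\big)+\frac1{8\pi}\int_{\R^3}|H_m|^2 .
\]
Recall that a uniformly magnetized ellipsoid creates a uniform field inside itself: $H_{m\1_\Lambda}=-4\pi\mathsf Dm$ on $\Lambda$, where the symmetric matrix $\mathsf D$ is the demagnetizing tensor \cite{Osb}.

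\begin{theo}[Minimizers in the dipolar case]\label{theo_dip}
Let $K=K_{dip}$ and $0<\varrho<\rho_{\max}$.
\begin{enumerate}
\item[i)] We have $\fin(\rho,m)\ge A\rho^2/2-C$. The functional $\cE_{dip}$ attains its minimum under the constraint $\int_\Lambda\rho=\varrho$, and this minimum is $e(\varrho)$.
\item[ii)] The set $\cM$ of its minimizers is convex and weakly compact in $L^2$. All its elements create the same field $H_m=H_*$, and for some $\zeta\in\R$ they satisfy
\begin{equation}\label{constitutive}
\big(\zeta-V,\ h+H_*\big)\in\partial\fin(\rho,m)\quad\text{a.e. in }\Lambda .
\end{equation}
\item[iii)] Let $\Lambda$ be an ellipsoid, $V=0$ and $h$ constant. Set $\widetilde f(\varrho,H)=\min_m\{\fin(\varrho,m)-H\cdot m\}$. Then there is a constant minimizer $(\varrho,m)$, and
\begin{equation}\label{BGW}
e(\varrho)=\widetilde f(\varrho,H)-2\pi\,m\cdot\mathsf Dm,\qquad H=h-4\pi\mathsf Dm .
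\end{equation}
Moreover, $\widetilde f(\varrho,h)$ is the infimum of $e(\varrho)$ over all ellipsoids of unit volume.
\end{enumerate}
\end{theo}

We postpone the proof to Appendix \ref{app_dip}.

\subsection{Derivation of the free energy and of the internal field}

\begin{theo}[Convergence of the free energy]\label{theo_main}
Let $K$ be as in \eqref{kernel} and let $w$ satisfy \eqref{tail} and \eqref{superstab}. Let the particles be classical, bosonic or fermionic, and let $T\ge0$. If $N/L^3\to\varrho\in(0,\rho_{\max})$, then
\begin{equation}\label{main}
\boxed{\lim_{L\to\infty}\frac{F_L(N)}{L^3}=e(\varrho),}
\end{equation}
and $e(\varrho)$ is finite. If $\varrho>\rho_{\max}$, both sides are $+\infty$.
\end{theo}

For dipoles in an ellipsoid, \eqref{main} and \eqref{BGW} give the shape dependence conjectured in \cite{BGW}. The free energy is a shape-independent function of the internal field, corrected by the demagnetizing energy.

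\begin{rem}[Examples]
Proposition \ref{prop_dom} below gives $\sum_{i<j}u_{ij}\ge-CQ$. A hard core bounds the numbers $n_z$, so that $Q\le C\cN$ and \eqref{superstab} holds. This covers dipolar hard spheres, with any dipole strength. If $v\ge c|x|^{-12}$ near the origin, counting the pairs in cubes of a small side $\delta$ gives $\sum v_{ij}\ge c'\delta^{-9}Q-C\delta^{-12}\cN$. This covers the Stockmayer fluid.
\end{rem}

Next we describe the equilibrium states. The rescaled field of the particles is created by the measure $L^{-3}\sum_i\mu_i\delta_{x_i/L}$. Its integral against a test field $\psi\in C_c^\infty(\R^3,\R^3)$ is the observable $\mathcal H_L(\psi)=S_L(0,H_\psi)$.

\begin{theo}[Convergence of states]\label{theo_states}
Let $K=K_{dip}$ and $N/L^3\to\varrho\in(0,\rho_{\max})$. Let $\gamma_L$ minimize \eqref{def_F} up to $o(L^3)$, as Gibbs states do. Then every weak limit point of the mean profiles $g\mapsto\av{S_L(g)}_{\gamma_L}$ belongs to $\cM$. If $\int g\cdot s$ takes a single value $c$ on $\cM$, then $\av{(S_L(g)-c)^2}_{\gamma_L}\to0$. In particular,
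\begin{equation}\label{field}
\Big\langle\Big(\mathcal H_L(\psi)-\int\psi\cdot H_*\Big)^2\Big\rangle_{\gamma_L}\longrightarrow0\qquad\text{for all }\psi\in C_c^\infty(\R^3,\R^3).
\end{equation}
\end{theo}

Some comments are in order.

The field has a deterministic limit even when several phases coexist. It solves the static Maxwell equations, with a constitutive law \eqref{constitutive} which is the same for all containers. In particular the susceptibility, or the dielectric constant, is a property of the material wherever it is defined. The last assertion of Theorem \ref{theo_dip} shows that $\fin(\varrho,\cdot)$ is determined by the limits \eqref{main}, and does not depend on our construction.

Taking $d=1$ and $\mu$ equal to a fixed unit vector gives a polarized Bose gas as in \cite{Tri}, or its fermionic version. Then \eqref{functional} is the dipolar Thomas--Fermi functional, with the exact local free energy in place of $a\rho^2/2$. The lower bound on $\fin$ is the analogue of the condition $a\ge4\pi b/3$ of \cite{Tri}.

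Our assumptions exclude induced moments, which \cite{BGW} also considers in zero field, and the endpoint $\varrho=\rho_{\max}$. We obtain no rate of convergence. For a general $K$, we do not claim that the infimum \eqref{def_e} is attained.

The method also applies to quantum spins, the setting of \cite{Gri}.

\begin{theo}[Quantum spins on a lattice]\label{theo_lattice}
Put a spin with state space $\mathbb C^d$ at each site of $\Z^3\cap L\Lambda$. Let $F_L$ be the free energy of $\sum_{i<j}u_{ij}-\sum_ih(x_i/L)\cdot\mu_i$, where $u$ satisfies \eqref{tail}. There is a function $f$, independent of $\Lambda$ and $h$, such that
\[
\lim_{L\to\infty}\frac{F_L}{L^3}=\inf_{m\in L^2(\Lambda)}\Big\{\int_\Lambda\big(f(m)-h\cdot m\big)+D(m)\Big\}.
\]
For $K=K_{dip}$, Theorems \ref{theo_dip} and \ref{theo_states} hold with the density variable removed.
\end{theo}

This is shown in Appendix \ref{app_lattice}.

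\section{Proof of Theorems \ref{theo_main} and \ref{theo_states}: derivation of the macroscopic free energy}\label{sec_proof}

\subsection{Preliminaries}

The main work is the lower bound. We first turn an arbitrary state into a random profile, constant on large cells, whose average macroscopic energy exceeds the free energy of the state by a small error at most. We then correct this profile so that it satisfies the constraints in \eqref{def_e}.

Consider a grid of cubes $c$ of integer side $r$, with vertices in $\Z^3$. The coarse-grained magnetization is
\[
m^{(r)}=\sum_c\1_c\ r^{-3}\sum_{i\,:\,x_i\in c}\mu_i .
\]
In the quantum case its components are operators. To estimate it in a state $\gamma$, we view $m^{(r)}\gamma^{1/2}$ as an $L^2$ function with values in a Hilbert space. This space consists of Hilbert--Schmidt operators, or of square integrable functions of the configuration in the classical case. We denote its norm by $\|\cdot\|_2$. The bound \eqref{CZ} and Pythagoras' theorem hold for such vector-valued functions. Since $m^{(r)}$ is an orthogonal projection of $m^{(1)}$, we have
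\begin{equation}\label{mQ}
\big\langle\|m^{(r)}\|_{L^2}^2\big\rangle\le\big\langle\|m^{(1)}\|_{L^2}^2\big\rangle\le C\av Q .
\end{equation}

\subsubsection{Estimating the pair potential by the local particle numbers}

The following bound is the counterpart of the domination of the long range potential by the kinetic energy in \cite{Tri}.

\begin{prop}[Domination of the tail]\label{prop_dom}
Let $X$ and $X'$ be two sets of particles, disjoint or equal. Let $Q_X$ and $Q_{X'}$ be the corresponding values of $Q$. Then, for all positions,
\[
\Big\|\sum_{i\in X,\ j\in X',\ i\ne j}u_{ij}\Big\|\le C\sqrt{Q_XQ_{X'}} .
\]
\end{prop}

\begin{proof}
Let $K_{zz'}=\int\1_z\,K\star\1_{z'}$, where $\1_z$ is the indicator of the unit cube at $z$. These matrices are bounded, and $|\nabla K(x)|\le C|x|^{-4}$. By \eqref{tail}, two particles in the cubes $z$ and $z'$ satisfy
\[
\|u_{ij}-\mu_i\cdot K_{zz'}\mu_j\|\le C(1+|z-z'|)^{-3-\alpha}.
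\]
By Young's inequality these errors sum to at most $C\sqrt{Q_XQ_{X'}}$. The main terms sum to $2D(m_X^{(1)},m_{X'}^{(1)})$, up to diagonal terms of size $O(Q_X)$ when $X=X'$. We conclude by \eqref{CZ} and \eqref{mQ}.
\end{proof}

\subsubsection{Interaction between cells}

Fix integers $k\ge5$ and $r\ge1$, and let $\ell=k^2r$. Constants denoted by $C$ do not depend on $k$ and $r$, and those denoted by $C_k$ do not depend on $r$. We consider a grid of cells $\cC_j$ of side $\ell$, each divided into subcells of side $r$. The inner cube $\cC_j^\circ$ is the set of points of $\cC_j$ at a distance larger than $kr$ from its boundary. The observable
\[
I=\|m^{(r)}-m^{(\ell)}\|_{L^2}^2
\]
measures how far the cells are from being uniformly magnetized. Like $Q$, it is a sum of terms which each involve one cell. Let $U^\off$ be the sum of $w_{ij}$ over the pairs of particles lying in different cells, and let
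\[
D^\off(m)=D(m)-\sum_jD(m\1_{\cC_j}).
\]
By \eqref{CZ}, the quadratic form $D^\off$ is bounded on $L^2$, uniformly in $\ell$.

\begin{lem}[Replacing cells by uniformly magnetized bodies]\label{lem_cells}
In any state whose particles lie in $\bigcup_j\cC_j^\circ$,
\begin{equation}\label{cells}
\big|\av{U^\off-D^\off(m^{(\ell)})}\big|\le C\av{k^{-\alpha}Q+k^{1/2}I}.
\end{equation}
If $\pi=(\ell,\gamma)$ is a pattern whose particles lie in $\cC_0^\circ$, then
\begin{equation}\label{one_cell}
\cF(\gamma)\ge\ell^3f(s_\pi)+D(m_\pi\1_{\cC_0})-C\av{k^{-\alpha}Q+k^{1/2}I}_\gamma .
\end{equation}
\end{lem}

\begin{proof}
Let $x_i$ and $x_{i'}$ lie in subcells $c$ and $c'$ of two different inner cubes. Then $|x_i-x_{i'}|\ge2kr$, so the core does not act, and
\[
\Big\|w_{ii'}-\mu_i\cdot\Big(r^{-6}\int_c\int_{c'}K(x-y)\,dx\,dy\Big)\mu_{i'}\Big\|\le\frac{Cr^\alpha}{|x_i-x_{i'}|^{3+\alpha}} .
\]
The sum of the right side over these pairs is at most $CQ\sum_{|z|\ge kr}r^\alpha|z|^{-3-\alpha}\le Ck^{-\alpha}Q$. Hence $\|U^\off-D^\off(m^{(r)})\|\le Ck^{-\alpha}Q$. By the boundedness of $D^\off$ and \eqref{mQ},
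\[
\big|\av{D^\off(m^{(r)})-D^\off(m^{(\ell)})}\big|\le C\av Q^{1/2}\av I^{1/2}\le C\av{k^{-1/2}Q+k^{1/2}I}.
\]
As $\alpha\le1/2$, this proves \eqref{cells}.

Now apply \eqref{cells} to independent copies of $\gamma$ in a cubic block of $J^3$ cells. Divide by $J^3$ and let $J\to\infty$. We find that the series in \eqref{def_phi} is bounded in absolute value by $C\av{k^{-\alpha}Q+k^{1/2}I}_\gamma$. Since $f(s_\pi)\le\varphi(\pi)$, we obtain \eqref{one_cell}.
\end{proof}

\subsection{From the many-body problem to random profiles}

\subsubsection{Moment estimates and choice of the scale}

Let $\gamma$ be a state in the interior $G$ of a finite union of unit cubes. Then $(B+1)\cN\le AQ/2+C|G|$, so \eqref{superstab} and \eqref{ideal} give the moment estimate
\begin{equation}\label{moment}
\cF(\gamma)\ge\frac A2\av Q_\gamma-C|G| .
\end{equation}
This is the only a priori information that we use. We call \emph{corridor} the union of the unit cubes which lie within a distance $2kr$ of the boundaries of the cells, and we denote by $Q^{\rm cor}$ its contribution to $Q$.

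\begin{lem}[A scale without oscillations]\label{lem_scale}
Let $k\ge5$ and $r_0\ge1$ be integers. For every state there is a grid of cells, with $r\ge r_0$ and $\ell=k^2r\le k^{2k}r_0$, such that
\[
\av I+\av{Q^{\rm cor}}\le\frac Ck\av Q .
\]
\end{lem}

\begin{proof}
Let $r_i=k^{2i}r_0$ for $0\le i\le k$. For $\tau\in\{0,\dots,r_k-1\}^3$, the grids of sides $r_i$ with a vertex at $\tau$ are nested. By Pythagoras' theorem and \eqref{mQ},
\[
\sum_{i=0}^{k-1}\big\langle\|m^{(r_i)}-m^{(r_{i+1})}\|_{L^2}^2\big\rangle\le C\av Q .
\]
For $(r,\ell)=(r_i,r_{i+1})$, a given unit cube belongs to the corridor for a fraction at most $12/k$ of the values of $\tau$. So the claimed inequality holds on average over $(i,\tau)$, and therefore for one choice.
\end{proof}

\subsubsection{Decomposition into patterns}

The next lemma plays the role which the de Finetti theorem has in \cite{Tri}. It splits the state of one cell into states whose total moment is almost sharp. We write $M=\sum_i\mu_i$ and $Y=(\cN,M)$.

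\begin{lem}[Measuring the moment of a cell]\label{lem_measure}
For every $k$ there is $r_0(k)$ such that the following holds when $r\ge r_0(k)$. Let $\gamma$ be a state in $\cC_0^\circ$ with $\cF(\gamma)<\infty$. There are operators $R_\sigma$, commuting with $\cN$, such that $\sum_\sigma R_\sigma^*R_\sigma=1$ and $R_\sigma\gamma R_\sigma^*=p_\sigma\gamma_\sigma$, where $(\ell,\gamma_\sigma)$ is a pattern whenever $p_\sigma>0$. Denoting its mean profile by $s_\sigma$, with $s_\sigma=0$ if $p_\sigma=0$, we have
\begin{gather}
\sum_\sigma p_\sigma\cF(\gamma_\sigma)\le\cF(\gamma)+\frac Ck\big(\av Q_\gamma+\ell^3\big),\label{meas1}\\
\sum_\sigma p_\sigma\av Q_{\gamma_\sigma}=\av Q_\gamma,\qquad\sum_\sigma p_\sigma\av I_{\gamma_\sigma}\le\av I_\gamma+\frac1k\av Q_\gamma,\label{meas2}\\
\ell^3\sum_\sigma\big\|R_\sigma(\ell^{-3}Y-s_\sigma)\gamma^{1/2}\big\|_2^2\le\frac Ck\big(\av Q_\gamma+\ell^3\big).\label{meas3}
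\end{gather}
\end{lem}

\begin{proof}
We use quantum notation. In the classical case the $R_\sigma$ are functions and all the commutators vanish. Fix a real $\theta\in C_c^\infty(-1,1)$ with $\sum_{\nu\in\Z}\theta(\cdot-\nu)^2=1$. Let $X^a=M^a/n$ in the $n$-particle sector, with $X^a=0$ if $n=0$. For $\sigma=(n,\nu)$, with $n\ge0$ and $\nu\in\Z^q$, set
\[
R_\sigma=\1_{\cN=n}\ \theta(kX^q-\nu_q)\cdots\theta(kX^1-\nu_1).
\]
Summing over $\nu_q$, then over $\nu_{q-1}$ and so on, we get $\sum R_\sigma^*R_\sigma=1$. Since $\|X^a\|\le C$, at most $C_k$ of these operators are nonzero for each $n$. They act on the spins only, so they commute with the kinetic energy, with $v$ and with $Q$.

We write $\theta$ as a Fourier integral and use $\|[e^{itX},Z]\|\le|t|\,\|[X,Z]\|$. For any operator $Z$ on the spins of $n$ particles, this gives
\begin{equation}\label{comm}
\|[R_\sigma,Z]\|+\Big\|\sum_\sigma R_\sigma^*ZR_\sigma-Z\Big\|\le\frac{C_k}n\max_a\|[M^a,Z]\| .
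\end{equation}
We apply this bound at fixed positions, for three choices of $Z$.

\smallskip\noindent\emph{Proof of \eqref{meas1}.} For $Z=\sum_{i<j}u_{ij}$, the right side of \eqref{comm} is at most
\[
C_k\max_i\sum_j(1+|x_i-x_j|)^{-3}\le C_k\sqrt Q\le Q/k+C_k,
\]
by the Cauchy--Schwarz inequality. For the entropy, write $\gamma=\sum_\sigma\gamma^{1/2}R_\sigma^*R_\sigma\gamma^{1/2}$. The term of index $\sigma$ has the same nonzero eigenvalues as $p_\sigma\gamma_\sigma$. The upper bound on the entropy of a mixture \cite{Weh} therefore gives
\[
\Ent(\gamma)\le\sum_\sigma p_\sigma\Ent(\gamma_\sigma)-\sum_\sigma p_\sigma\log p_\sigma .
\]
The entropy of $(p_\sigma)$ is at most $C_k+\log(1+\av\cN)\le C_k+\av Q/k$. This proves \eqref{meas1} as soon as $\ell^3\ge kC_k$. Since $\cF$ is bounded below on states in $\cC_0$, it also shows that $\cF(\gamma_\sigma)<\infty$ when $p_\sigma>0$.

\smallskip\noindent\emph{Proof of \eqref{meas2}.} The identity holds because $R_\sigma$ commutes with $Q$. Next, $I=\sum_{i,j}b_{ij}\,\mu_i\cdot\mu_j$ with $|b_{ij}|\le r^{-3}$. For $Z=I$, the right side of \eqref{comm} is thus at most $C_kn/r^3$, which is at most $Q/k$ for large $r$.

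\smallskip\noindent\emph{Proof of \eqref{meas3}.} The first component of $Y$ gives no contribution. For $Z=M^a$, the commutator with $R_\sigma$, or with any of its factors, has norm at most $C_k$. In the product $(M^a-n\nu_a/k)R_\sigma$, we move the first factor next to $\theta(kX^a-\nu_a)$, on whose range it is bounded by $n/k$. Summing over $\nu$ as before, we obtain
\[
\sum_\sigma\big\|(M-n\nu/k)R_\sigma\gamma^{1/2}\big\|_2^2\le Ck^{-2}\av{\cN^2}_\gamma+C_k .
\]
The left side can only decrease if $n\nu/k$ is replaced by the mean value $\av M_{\gamma_\sigma}$. Commuting $M$ with $R_\sigma$ once more and using $\cN^2\le\ell^3Q$, we get \eqref{meas3} for large $r$.
\end{proof}

\subsubsection{Lower bound via random profiles}

We denote by $\Lambda_t$ the open $t$-neighborhood of $\Lambda$.

\begin{prop}[From states to random profiles]\label{prop_random}
Let $\gamma_L$ be $N$-particle states in $L\Lambda$, with $N\le CL^3$ and $\cF(\gamma_L)\le CL^3$, along a sequence $L\to\infty$. There are numbers $t_L\to0$ and random profiles $\mathbf s_L\in L^2(\Lambda_{t_L})$, with finitely many realizations and of mass at most $N/L^3$, such that
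\begin{equation}\label{random_energy}
\E\,\cE_0(\mathbf s_L)\le L^{-3}\cF(\gamma_L)+o(1)
\end{equation}
and, for every bounded continuous $g$,
\begin{equation}\label{random_moments}
\av{S_L(g)^p}_{\gamma_L}-\E\Big(\int g\cdot\mathbf s_L\Big)^p\longrightarrow0,\qquad p=1,2 .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{moment} we have $\av Q\le CL^3$. Let $k=k(L)$ tend to infinity so slowly that $k^{2k}r_0(k)=o(L)$. Lemma \ref{lem_scale} provides a grid with $r\ge r_0(k)$, $\ell=o(L)$ and
\begin{equation}\label{good}
\av I+\av{Q^{\rm cor}}\le CL^3/k .
\end{equation}
Below, $j$ runs over the cells which meet $L\Lambda$. Their total volume is at most $CL^3$.

\smallskip\noindent\emph{Step 1: emptying the corridor.} Take functions $\chi,\chi'\ge0$ with $\chi^2+\chi'^2=1$, such that $\chi$ is supported in $\bigcup_j\cC_j^\circ$ and $\chi'$ in the corridor. In the quantum case we take them smooth, with gradients at most $C/(kr)$. In the classical case we take indicator functions. We label each particle as \emph{kept} or \emph{discarded}, with the probabilities $\chi^2$ and $\chi'^2$. In the quantum case, this means that we apply the isometry $\psi\mapsto\chi\psi\oplus\chi'\psi$ to every particle.

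The result is a state $\widetilde\gamma$ of a composite system, with one factor for the kept particles of each cell and one for the discarded particles. Let $\gamma_j$ and $\gamma'$ be its marginals. For fermions the signs in the tensor product play no role, because all the observables we use preserve the particle number of each factor. The state $\widetilde\gamma$ has the same entropy as $\gamma_L$, and the same expectations for functions of the positions and spins which ignore the labels. By the IMS formula, its kinetic energy exceeds that of $\gamma_L$ by at most $CN/k^2$.

We use the subadditivity of the entropy. Between kept and discarded particles, we drop the cores and bound the tails by Proposition \ref{prop_dom}. This gives
\[
\cF(\gamma_L)\ge\sum_j\cF(\gamma_j)+\av{U^\off}_{\rm kept}+\cF(\gamma')-C\av Q^{1/2}\av{Q^{\rm cor}}^{1/2}-CN/k^2 .
\]
The discarded particles occupy a volume $O(L^3/k)$, so $\cF(\gamma')\ge-CL^3/k$ by \eqref{moment}. By \eqref{mQ}, applied to the discarded particles, and \eqref{good},
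\begin{equation}\label{good_kept}
\sum_j\av I_{\gamma_j}\le2\av I+C\av{Q^{\rm cor}}\le CL^3/k,\qquad\sum_j\av Q_{\gamma_j}\le CL^3 .
\end{equation}
We can now apply \eqref{cells} to the kept particles, and we find
\begin{equation}\label{step1}
\cF(\gamma_L)\ge\sum_j\cF(\gamma_j)+\av{D^\off(m^{(\ell)})}_{\rm kept}-Ck^{-\alpha}L^3 .
\end{equation}

\smallskip\noindent\emph{Step 2: measuring all the cells.} Apply Lemma \ref{lem_measure} to each $\gamma_j$, after a translation. For $\boldsymbol\sigma=(\sigma_j)$ let $R_{\boldsymbol\sigma}=\prod_jR_{j,\sigma_j}$. The factors commute, since they act on different cells. We draw $\boldsymbol\sigma$ with probability $\|R_{\boldsymbol\sigma}\widetilde\gamma^{1/2}\|_2^2$, so that $\sigma_j$ has the law $(p_{j,\sigma})_\sigma$. Define
\[
\mathbf s=(\boldsymbol\rho,\mathbf m)=\sum_js_{j,\sigma_j}\1_{\cC_j},\qquad\mathbf s_L=\mathbf s(L\,\cdot).
\]
The mass of $\mathbf s$ is the number of kept particles, and $\mathbf s_L$ is supported in $\Lambda_{2\ell/L}$. We combine \eqref{meas1} with \eqref{one_cell} for each pattern, and we bound the errors by \eqref{meas2} and \eqref{good_kept}. This yields
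\begin{equation}\label{step2}
\sum_j\cF(\gamma_j)\ge\E\Big[\int f(\mathbf s)+\sum_jD(\mathbf m\1_{\cC_j})\Big]-Ck^{-\alpha}L^3 .
\end{equation}

\smallskip\noindent\emph{Step 3: comparing the correlations.} Let $Y_j$ be the particle number and the moment of the kept particles in $\cC_j$. In the direct sum over $\boldsymbol\sigma$ of copies of our Hilbert space, consider
\[
\Xi=\big(R_{\boldsymbol\sigma}\widetilde\gamma^{1/2}\big)_{\boldsymbol\sigma},\qquad
\xi_j=\big(R_{\boldsymbol\sigma}\,\ell^{-3}Y_j\,\widetilde\gamma^{1/2}\big)_{\boldsymbol\sigma},\qquad
\eta_j=\big(s_{j,\sigma_j}R_{\boldsymbol\sigma}\widetilde\gamma^{1/2}\big)_{\boldsymbol\sigma}.
\]
The vector $\Xi$ has norm one, and $\xi_j,\eta_j$ have $1+q$ components. Since $\sum R_{\boldsymbol\sigma}^*R_{\boldsymbol\sigma}=1$, the scalar products of the $\xi_j$ with $\Xi$ and with each other are the first and second moments of the observables $\ell^{-3}Y_j$. Those of the $\eta_j$ are the first and second moments of the random variables $s_{j,\sigma_j}$. In $\|\xi_j-\eta_j\|^2$ the outcomes of the other cells can be summed out, so \eqref{meas3} gives
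\begin{equation}\label{coupling}
\ell^3\sum_j\|\xi_j-\eta_j\|^2\le CL^3/k,\qquad\text{while}\qquad\ell^3\sum_j\|\xi_j\|^2\le C\av Q\le CL^3 .
\end{equation}
As $D^\off$ is bounded on $L^2$, we deduce that
\[
\big|\av{D^\off(m^{(\ell)})}_{\rm kept}-\E D^\off(\mathbf m)\big|\le Ck^{-1/2}L^3 .
\]
Together with \eqref{step1} and \eqref{step2}, this gives
\[
\cF(\gamma_L)\ge\E\Big[\int f(\mathbf s)+D(\mathbf m)\Big]-Ck^{-\alpha}L^3 ,
\]
which is \eqref{random_energy} by scale invariance.

Finally, let $c_j$ be the center of $\cC_j$. The square of the number of discarded particles is at most $CL^3Q^{\rm cor}$, and $\ell=o(L)$. Hence $S_L(g)-L^{-3}\sum_jg(c_j/L)\cdot Y_j$ tends to zero in mean square. By \eqref{coupling} and the Cauchy--Schwarz inequality,
\[
\Big\|(\ell/L)^3\sum_jg(c_j/L)\cdot(\xi_j-\eta_j)\Big\|\le Ck^{-1/2}\|g\|_{L^\infty}.
\]
Also $(\ell/L)^3\sum_jg(c_j/L)\cdot s_{j,\sigma_j}=\int g\cdot\mathbf s_L+o(1)$, uniformly in $\boldsymbol\sigma$. All these observables and random variables are bounded, and \eqref{random_moments} follows.
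\end{proof}

\subsection{From random profiles to the macroscopic problem}

The profiles $\mathbf s_L$ may stick out of $\Lambda$, and their mass is not exactly $\varrho$. Some care is needed to correct this, since their $L^2$ norm could concentrate at the boundary.

\begin{lem}[Restoring the constraints]\label{lem_restore}
Let $t_n\to0$ and $s_n\in L^2(\Lambda_{t_n})$, with $\int\rho_n\to\varrho>0$ and $\sup_n\cE(s_n)<\infty$. Then $\varrho\le\rho_{\max}$. If $\varrho<\rho_{\max}$, then along a subsequence there are $s_n'\in L^2(\Lambda)$ of mass $\varrho$ such that
\[
\|s_n'-s_n\|_{L^1}\to0,\qquad\cE(s_n')\le\cE(s_n)+o(1).
\]
In particular, $\liminf\cE(s_n)\ge e(\varrho)$.
\end{lem}

\begin{proof}
The first claim holds because $\rho_n\le\rho_{\max}$ a.e. and $|\Lambda_{t_n}|\to1$. By \eqref{macro_stab}, the sequence $(s_n)$ is bounded in $L^2$. We may assume that $|s_n|^2dx$ converges weakly to a finite measure $\kappa$.

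\smallskip\noindent\emph{The boundary.} Let $O_\delta=\{x\in\Lambda:\dist(x,\partial\Lambda)>\delta\}$. Since $f(0)=0$,
\[
\cE(s_n)=\cE(s_n\1_{O_\delta})+\cE(s_n\1_{O_\delta^c})+2D(m_n\1_{O_\delta},m_n\1_{O_\delta^c}).
\]
The second term is at least $-C|\Lambda_{t_n}\setminus O_\delta|$, by \eqref{macro_stab}. For the third one, take $0<\delta'<\delta$. We use \eqref{CZ} on $O_{\delta'}\setminus O_\delta$ and the pointwise bound on $K$ outside $O_{\delta'}$. Its absolute value is then at most
\[
C\|s_n\|_{L^2(O_{\delta'}\setminus O_\delta)}+C(\delta-\delta')^{-3}|\Lambda_{t_n}\setminus O_{\delta'}|^{1/2}.
\]
As $n\to\infty$ and then $\delta'\to0$, the upper limit of this expression is at most $C\kappa(\Lambda\setminus O_\delta)^{1/2}$. This tends to zero with $\delta$, because $\Lambda$ is open. We can therefore replace $s_n$ by $s_n\1_{O_{\delta_n}}$, with $\delta_n\to0$ slowly enough. The energy increases by at most $o(1)$, and the change tends to zero in $L^1$.

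\smallskip\noindent\emph{The mass.} Suppose that $\int\rho_n<\varrho$. Pick $s^*$ with $f(s^*)<\infty$ and $\rho^*>\varrho$. The measure of $\{x\in\Lambda:\rho_n\le(\varrho+\rho^*)/2\}$ is bounded away from zero. We reach the mass $\varrho$ by replacing $s_n$ with $s^*$ on a subset of measure $O(\varrho-\int\rho_n)$. Suppose next that $\int\rho_n>\varrho$. By the $L^2$ bound, the measure of $\{\varrho/2\le\rho_n\le b\}$ is bounded away from zero for some fixed large $b$. We replace $s_n$ with $0$ on a subset of measure $O(\int\rho_n-\varrho)$. In both cases only bounded values are modified, on a set of vanishing measure. By \eqref{CZ} and the lower bound on $f$, the energy increases by at most $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_main}]
By \eqref{macro_stab}, $e(\varrho)>-\infty$. If $\varrho<\rho_{\max}$, a profile $s^*\1_E$ with $\rho^*|E|=\varrho$ shows that $e(\varrho)<\infty$. If $\varrho>\rho_{\max}$, then $e(\varrho)=+\infty$.

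\smallskip\noindent\emph{Lower bound.} Consider a sequence along which $F_L(N)\le CL^3$, and let $\gamma_L$ minimize \eqref{def_F} up to $o(L^3)$. We apply Proposition \ref{prop_random}. By \eqref{random_moments} with $g=(V,-h)$,
\begin{equation}\label{final_lower}
\E\,\cE(\mathbf s_L)\le L^{-3}F_L(N)+o(1).
\end{equation}
By \eqref{random_moments} with $g=(1,0)$, the mass of $\mathbf s_L$ tends to $\varrho$ in probability. Since $\cE(\mathbf s_L)\ge-C$, we can select realizations whose mass tends to $\varrho$ and whose energy is at most $L^{-3}F_L(N)+o(1)$. Lemma \ref{lem_restore} shows that no such sequence exists if $\varrho>\rho_{\max}$, and that $\liminf L^{-3}F_L(N)\ge e(\varrho)$ if $\varrho<\rho_{\max}$.

\smallskip\noindent\emph{Upper bound.} Let $\varrho<\rho_{\max}$, and let $s\in L^2(\Lambda)$ have mass $\varrho$ and finite energy. We write $o_\varepsilon(1)$ for quantities which tend to zero with $\varepsilon$. As in the proof of Lemma \ref{lem_restore}, we can raise the mass to $\varrho+\varepsilon$ at a cost $o_\varepsilon(1)$. By \eqref{approx} and Lemma \ref{lem_trial}, for large $L$ there is then an $N'$-particle state $\gamma'$ in $L\Lambda$ with
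\[
N\le N'\le N+2\varepsilon L^3,\qquad L^{-3}\cF(\gamma')+\av{S_L(V,-h)}_{\gamma'}\le\cE(s)+o_\varepsilon(1).
\]
Let $\gamma$ and $\gamma''$ be its normalized marginals on $N$ and $N'-N$ particles. By the subadditivity of the entropy, and since $N'!\ge N!\,(N'-N)!$ in the classical case, we have $\cF^0(\gamma)+\cF^0(\gamma'')\le\cF^0(\gamma')$. By \eqref{ideal} with $t=\varepsilon^{-1/2}$, we have $\cF^0(\gamma'')\ge-C\sqrt\varepsilon L^3$. Moreover, $\av U_{\gamma'}\ge-BN'$ implies
\[
\av U_\gamma=\frac{N(N-1)}{N'(N'-1)}\av U_{\gamma'}\le\av U_{\gamma'}+2B(N'-N),
\]
and the external energy changes by $O(N'-N)$. Using $\gamma$ as a trial state, we get $\limsup L^{-3}F_L(N)\le\cE(s)+o_\varepsilon(1)$. It remains to let $\varepsilon\to0$ and to optimize over $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_states}]
Let $\mathbf s_L$ be as above. Choose events $\mathcal A_L$, of probability tending to one, on which the mass tends to $\varrho$ uniformly. By Lemma \ref{lem_restore}, $\min_{\mathcal A_L}\cE(\mathbf s_L)\ge e(\varrho)-o(1)$. Together with \eqref{final_lower}, \eqref{main} and $\cE(\mathbf s_L)\ge-C$, this shows that $\cE(\mathbf s_L)\to e(\varrho)$ in probability. After shrinking $\mathcal A_L$, we may assume that this convergence is also uniform on $\mathcal A_L$.

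Take any sequence of realizations in $\mathcal A_L$. By Lemma \ref{lem_restore}, a subsequence differs by $o(1)$ in $L^1$ from a minimizing sequence for \eqref{def_e}. Since $\cE_{dip}\le\cE$, Theorem \ref{theo_dip} shows that the latter is also minimizing for $\cE_{dip}$, so it has a weak limit point in $\cM$. Hence, for every $g$,
\begin{equation}\label{support}
\limsup_{L\to\infty}\ \max_{\mathcal A_L}\int g\cdot\mathbf s_L\le\max_{s\in\cM}\int g\cdot s .
\end{equation}
The variables $\int g\cdot\mathbf s_L$ are uniformly bounded, so \eqref{random_moments} gives the same bound on $\limsup\av{S_L(g)}$. As $\cM$ is convex and weakly compact, the first claim follows from the Hahn--Banach theorem.

If $\int g\cdot s=c$ on $\cM$, then \eqref{support} for $\pm g$ shows that $\int g\cdot\mathbf s_L\to c$ in probability, and thus in mean square. The second claim follows from \eqref{random_moments}. For \eqref{field}, note that $H_\psi$ is bounded and continuous, and that $\int H_\psi\cdot m=\int\psi\cdot H_m=\int\psi\cdot H_*$ on $\cM$.
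\end{proof}

\section*{Appendices}
\appendix

\section{Proof of Theorem \ref{theo_dip}: convexity in the dipolar case}\label{app_dip}

Let $f_1(\rho,m)=f(\rho,m)-\frac{2\pi}3|m|^2$. The formula for $\widehat K$ gives
\[
\cE_0(s)=\int f_1(s)+\frac1{8\pi}\int|H_m|^2 ,
\]
so that $\cE_{dip}\le\cE$ on $L^2(\Lambda)$. The special feature of dipoles is that $\Gamma(p)m=0$ when $p\perp m$.

\subsubsection*{Proof of i)}
Fix a vector $s=(\rho,m)$, and choose coordinates whose first axis is orthogonal to $m$. For the plate $P_t=[0,t]\times[0,1]^2$, dominated convergence gives
\begin{equation}\label{plate}
\frac1{|P_t|}\int|H_{m\1_{P_t}}|^2=C\int\big|\Gamma(p_1/t,p_2,p_3)m\big|^2\,|\widehat{\1_{P_1}}(p)|^2\,dp\ \underset{t\to0}{\longrightarrow}\ 0 .
\end{equation}
Applying \eqref{macro_stab} to $s\1_{P_t}$, we find $f_1(s)\ge A\rho^2/2-C$. This bound is convex, so it holds for $\fin$ as well. The domain of $\fin$ lies in the cone $\{|m|\le C\rho\}$. Hence $\cE_{dip}$ is coercive, convex and lower semicontinuous on $L^2(\Lambda)$. Its minimizers of mass $\varrho$ form a nonempty, convex and weakly compact set $\cM$, and the minimum is at most $e(\varrho)$.

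For the reverse inequality we use laminates, as in \cite{JK,DeS}. Suppose that a profile $s$ takes the constant value $\lambda s'+(1-\lambda)s''$ on a measurable set $E$, with $0<\lambda<1$. Choose a unit vector $p_0\perp m'-m''$. Let $\phi$ be the $1$-periodic function equal to $1-\lambda$ on $[0,\lambda)$ and to $-\lambda$ on $[\lambda,1)$, and set
\[
s_n(x)=s(x)+\phi(n\,p_0\cdot x)\,\1_E(x)\,(s'-s'').
\]
On $E$ this profile takes the values $s'$ and $s''$, in proportions which tend to $\lambda$ and $1-\lambda$, and $s_n\rightharpoonup s$. For every integer $\nu\ne0$ and every $p$, we have $\Gamma(p+2\pi n\nu p_0)(m'-m'')\to0$. We approximate $\phi$ in $L^2(0,1)$ by trigonometric polynomials of mean zero and use dominated convergence. This shows that $H_{m_n}\to H_m$ strongly in $L^2$. By iteration, any finite convex combination can be split into its constituents, with arbitrarily small changes of the field energy, of the mass and of the external energy.

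Now let $s\in\cM$. As in the proof of \eqref{approx}, we approximate $s$ in $L^2$, and $\fin(s)$ in $L^1$, using a profile with finitely many values. By the definition of the convex envelope, each value $s_0$ is arbitrarily close to a convex combination $\sum\lambda_is_i$ for which $\sum\lambda_if_1(s_i)$ is arbitrarily close to $\fin(s_0)$. Splitting these combinations, we obtain profiles in $L^2(\Lambda)$ whose mass tends to $\varrho$ and whose energy $\cE$ tends to $\cE_{dip}(s)$. Lemma \ref{lem_restore} then gives $e(\varrho)\le\cE_{dip}(s)$.

\subsubsection*{Proof of ii)}
The field energy is a strictly convex function of $H_m$, and the rest of $\cE_{dip}$ is convex. So $H_m$ is the same for all minimizers. The minimum of $\cE_{dip}$ is a convex function of the mass, finite near $\varrho$. Let $\zeta$ be a subgradient at $\varrho$. Every $s\in\cM$ minimizes $\cE_{dip}-\zeta\int\rho$ without constraint. The field energy is differentiable, with gradient $-H_m$. Therefore $s$ also minimizes
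\[
(\rho',m')\mapsto\int_\Lambda\Big(\fin(\rho',m')-(\zeta-V)\rho'-(h+H_*)\cdot m'\Big).
\]
It must then minimize the integrand at almost every point, which is \eqref{constitutive}.

\subsubsection*{Proof of iii)}
Write $m=\overline m\1_\Lambda+m'$ with $\int m'=0$. Since $H_{\overline m\1_\Lambda}$ is constant on $\Lambda$, the two parts do not interact, and the field energy is at least $2\pi\,\overline m\cdot\mathsf D\overline m$. By Jensen's inequality for $\fin$,
\begin{equation}\label{ellipsoid}
e(\varrho)=\min_{m\in\R^3}\big\{\fin(\varrho,m)-h\cdot m+2\pi\,m\cdot\mathsf Dm\big\}.
\end{equation}
At a minimizer, $H=h-4\pi\mathsf Dm$ is a subgradient of $\fin(\varrho,\cdot)$. This means that $\fin(\varrho,m)-H\cdot m=\widetilde f(\varrho,H)$, and \eqref{BGW} follows. Finally, \eqref{ellipsoid} is at least $\widetilde f(\varrho,h)$. The computation \eqref{plate} applies to ellipsoids flattened in a direction orthogonal to a given $m$, and shows that $m\cdot\mathsf Dm\to0$ for them. This proves the last assertion. \qed

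\section{Proof of Theorem \ref{theo_lattice}: lattice spins}\label{app_lattice}

Each unit cube now contains one spin, so $Q$ is the number of spins. There is no kinetic energy and no core. By Proposition \ref{prop_dom}, any state of $n$ spins has $|\cF|\le Cn$. By the same proposition, adding or tracing out $\varepsilon L^3$ spins in a system of $O(L^3)$ spins changes $\cF$ by $O(\sqrt\varepsilon L^3)$.

A pattern is now a state of all the $\ell^3$ spins of a cell, and we define $f(m)$ by \eqref{def_phi} and \eqref{def_f}. Lemma \ref{lem_trial} holds for the spins of the chosen cells, with the same proof. It shows that $|\varphi|\le C$, so $f$ is bounded on its domain, which is compact. For the upper bound, we use \eqref{approx} with cubes which cover $\Lambda$ up to a measure $\varepsilon$, and we put the remaining spins in the maximally mixed state.

For the lower bound, we first check that \eqref{cells} holds for completely filled cells. The spins outside the inner cubes form a fraction at most $C/k$ of each cell. Removing them changes $U^\off$ by $O(k^{-1/2}Q)$, by Proposition \ref{prop_dom} applied to the whole system and to each cell. By \eqref{CZ} and \eqref{mQ}, it changes $\av{D^\off(m^{(\ell)})}$ by $O(k^{-1/2}Q)$ and $\av I^{1/2}$ by $O((Q/k)^{1/2})$. These errors fit in the right side of \eqref{cells}, and \eqref{one_cell} follows as before. The proofs of Lemmas \ref{lem_scale} and \ref{lem_measure} are unchanged.

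In the proof of Proposition \ref{prop_random}, we replace Step 1 by tracing out the spins of the cells which are not contained in $L\Lambda$. There are $o(L^3)$ such spins. The subadditivity of the entropy and \eqref{cells} then give \eqref{step1}, up to $o(L^3)$. Steps 2 and 3 are unchanged. We extend the random profile to the rest of $\Lambda$ by a fixed point of the domain of $f$, which changes its energy by $o(1)$. Every realization is then admissible, so Lemma \ref{lem_restore} is not needed, and the lower bound follows.

When $K=K_{dip}$, the function $f_1$ is bounded on a compact domain, so that $\cE_{dip}$ is coercive. The rest of Appendix \ref{app_dip} and the proof of Theorem \ref{theo_states} apply with the mass constraint omitted. \qed

\end{document}
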